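# Lipschitz Envelopes and the Size of Semidefinite Relaxations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider certifying, with a semidefinite program, that a corner $y$ of a cube is far from every point of a design $X$. The distance from $y$ to $X$ is the minimax uncertainty at $y$ of a Lipschitz function observed to vanish on $X$. For suitable $X$, it is also the least fraction of violated equations in an instance of Max-3XOR. How large must the program be? We show that if $X$ supports a distribution with enough independence, small programs certify almost no corners. Hence every semidefinite relaxation that beats the trivial ratio $1/2$ for Max-3XOR, or $7/8$ for Max-3SAT, by a constant has size $\exp(\Omega((n/\log n)^{1/3}))$ on $n$ variables. The best previous bound we know is quasipolynomial. We also exhibit a polynomial-size ReLU network in dimension $p$ with Lipschitz constant at most $1$, no close approximation of which has a polynomial-size semidefinite certificate for a constant below $p^{1/4-o(1)}$.

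**Key words.** semidefinite relaxation, extension complexity, constraint satisfaction, Lipschitz envelope, bounded independence

## 1. Introduction

This paper bounds the size of semidefinite relaxations for constraint satisfaction. The bounds apply to every relaxation in which the instance enters through the objective, not only to a particular hierarchy.

A random assignment satisfies half the equations of a Max-3XOR instance and $7/8$ of the clauses of a Max-3SAT instance, on average. Improving either ratio by a constant is NP-hard [1]. Unconditional bounds for relaxations on $n$ variables include the following:

- Sum-of-squares hierarchy: degree $\Omega(n)$ is needed [2, 3].
- Arbitrary linear programs: quasipolynomial size is needed [4]. Kothari, Meka and Raghavendra [5] improved this to $\exp(n^{c})$, and [6] treats random instances.
- Arbitrary semidefinite programs: Lee, Raghavendra and Steurer [7] showed that size $n^{\Omega(\log n/\log\log n)}$ is needed. For an *exact* description of the correlation polytope they obtained $\exp(\Omega(n^{2/13}))$.

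Do semidefinite programs, like linear ones, need size $\exp(n^c)$ to beat a random assignment? The question is left open by [5, 7], and we know of no later answer. We show that they do, for every $c<1/3$.

We borrow terminology from the analysis of emulators by Regier and Stark [8]. They express what data leave undetermined about a Lipschitz function through its upper and lower envelopes, and they evaluate those envelopes at the corners of the cube. They also bound the volume of the balls that the observations control, and construct a hard function that is constant outside those balls. Here such an envelope encodes a constraint satisfaction problem, a union bound resembling their volume bound shows that most instances are far from satisfiable, and a function of the same form as theirs separates true from certified Lipschitz constants.

The remaining step is to show that a small semidefinite program cannot tell a typical corner from a design point. We smooth its dual solution as a function of the corner, discard the high-degree terms, and evaluate the result on the design. This is a form of pseudocalibration [9]. The difficulty is to keep the result positive semidefinite. Approximating a factorization by low-degree squares is also central to [7]. Our new ingredient is a decomposition into squares whose error decays geometrically, at a rate independent of the size of the matrices.

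Section 2 fixes notation. Section 3 gives the decomposition, and section 4 derives bounds on the size of certificates. Section 5 applies them to constraint satisfaction, the correlation polytope, and Lipschitz networks. Section 6 treats denser instances, and section 7 concludes. Proofs not given in the text are in appendix A.

## 2. Notation and problem formulation

| symbol | meaning |
|---|---|
| $Q$ | the corners $\{-1,1\}^p$, with the uniform distribution |
| $X$, $\xi$ | the design $X\subset Q$, and a random point of $X$ |
| $d(x,y)$ | fraction of coordinates in which $x$ and $y$ differ |
| $\mathcal E(y)$ | minimax uncertainty at $y$ |
| $v(y)$ | lower bound on $\mathcal E(y)$ given by a relaxation |
| $R$ | size of a relaxation or factorization |
| $\Delta$, $w$ | order of independence of $\xi$, and $w=\lfloor\Delta/2\rfloor$ |
| $T_t$ | noise operator |

*Table 1. Principal notation.*

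Suppose a function is 1-Lipschitz for $d$ and vanishes on $X$. Its envelopes are $\pm\mathcal E$, where
$$\mathcal E(y)\equiv\min_{x\in X}d(x,y).$$
Thus $\mathcal E(y)$ is the minimax uncertainty at $y$ in the sense of [8]. By Hoeffding's inequality and the union bound, a uniform corner satisfies
$$\Pr\{\mathcal E(y)<\tfrac12-\epsilon\}\le \#X\cdot e^{-2\epsilon^2p}. \tag{1}$$

**Definition.** A *semidefinite relaxation of size $R$* for $X$ consists of

- the intersection $S$ of the cone of $R\times R$ positive semidefinite (PSD) matrices with an affine subspace,
- a point $Z_x\in S$ for each $x\in X$, and
- an affine function $\ell_y$ for each $y\in Q$, satisfying $\ell_y(Z_x)=d(x,y)$ for all $x\in X$.

Its *value* is $v(y)\equiv\inf_S\ell_y\le\mathcal E(y)$. A function $M(x,y)$ has a *PSD factorization of size $R$* if $M(x,y)=\operatorname{tr}(P(x)H(y))$ for $R\times R$ PSD matrices $P(x)$ and $H(y)$.

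A relaxation of a constraint satisfaction problem is defined in the same way, as in [7]. It has one point of $S$ per assignment and one affine function per instance. The next fact is standard [10].

**Proposition 1.** *If a relaxation of size $R$ has $v\ge\theta$ on $Y\subset Q$, then $(d(x,y)-\theta)\mathbf 1_Y(y)$ has a PSD factorization of size $R+1$ on $X\times Q$.*

For a matrix-valued function $G$ on $Q$, let $\|G\|\equiv(\mathbb E\|G(y)\|_F^2)^{1/2}$, where $\|\cdot\|_F$ is the Frobenius norm. Write $G^{=j}$ and $G^{\le j}$ for the parts of its Fourier expansion of degree $j$ and of degree at most $j$. The operator $T_t$ multiplies $G^{=j}$ by $e^{-tj}$. Equivalently, it averages $G$ over independent flips of the coordinates, each with probability $(1-e^{-t})/2$. It therefore preserves positive semidefiniteness.

Throughout, $\xi$ is *$\Delta$-wise independent*, with $2\le\Delta\le p$: any $\Delta$ of its coordinates are independent and uniform. Polynomials of degree at most $\Delta$ then have the same mean at $\xi$ as on $Q$. In particular,
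$$\mathbb E\|G^{\le w}(\xi)\|_F^2=\|G^{\le w}\|^2\le\|G\|^2. \tag{2}$$
Logarithms are natural unless marked otherwise.

## 3. Bounds on the loss of positivity

Truncating the Fourier expansion of a PSD-valued function can destroy positivity. For a smoothed function the damage is small on most of $Q$. But $X$ may be an exponentially small part of $Q$, so the damage could be concentrated there. This section shows that it is not.

The idea is to subtract the square of a smooth function, take the square root of what remains, and repeat.

**Proposition 2.** *Let $H$ map $Q$ to $R\times R$ matrices, with $0\preceq H\preceq I$. For every $\tau>0$ and integer $k\ge1$, there are functions $0\preceq\psi_i\preceq I$ and $H_k\succeq0$ with*
$$T_{k\tau}H=\sum_{i=0}^{k-1}T_{(k-1-i)\tau}\big[(T_\tau\psi_i)^2\big]+H_k,\qquad \|H_k\|\le 2^{-k/2}\sqrt R .$$

Each $T_\tau\psi_i$ is close to a polynomial of low degree. The square of that polynomial is PSD at every corner, including those in $X$. Equation (2) carries the approximation errors from $Q$ to $X$.

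**Theorem 3.** *Let $0<t\le1$, and let $k\ge1$ be an integer with*
$$\Delta\ge 30\,k^3t^{-2}\log(3p). \tag{3}$$
*For every $H$ as in proposition 2, there is a PSD-valued function $\Gamma$ on $Q$ with*
$$\mathbb E\,\big\|(T_tH)^{\le w}(\xi)-\Gamma(\xi)\big\|_F\le 4R\,2^{-k/2}.$$

## 4. Bounds on the size of a certificate for a fixed design

### 4.1. Lower bounds

For a real function $M$ on $X\times Q$, define
$$\tilde{\mathbb E}M\equiv\mathbb E\Big[\big(T_tM(\xi,\cdot)\big)^{\le w}(\xi)\Big].$$
That is, we smooth and truncate in the second argument, then set both arguments equal to $\xi$. The functional $\tilde{\mathbb E}$ is linear, but it can be negative on nonnegative functions. It cannot be very negative on a function with a small factorization.

**Theorem 4.** *Suppose $0<t\le1$ and (3) holds. If $M\le B$ has a PSD factorization of size $R$, then*
$$\tilde{\mathbb E}M\ge-4BR^2\,2^{-k/2}.$$

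On the other hand, $\tilde{\mathbb E}$ treats a typical corner as if it were within distance $t/2$ of the design. Comparing the two facts gives our main bound.

**Corollary 5.** *Let $0<\theta\le1$ and $k=\lfloor(\theta^2\Delta/(30\log 3p))^{1/3}\rfloor$. For every relaxation of size $R$, the fraction of corners with $v(y)\ge\theta$ is at most*
$$8\,\theta^{-1}(R+1)^2\,2^{-k/2}.$$

### 4.2. Certified Lipschitz constants

Say that $K$ is *certified for $N:\mathbb R^p\to\mathbb R$ with size $R$* if
$$K^2\|x-y\|_2^2/p-(N(x)-N(y))^2 \tag{4}$$
has a PSD factorization of size $R$ on $Q\times Q$. Such a factorization proves that $N$ is $K$-Lipschitz on $Q$ for the metric $\|x-y\|_2/\sqrt p$. Functions certified in this way have nearly the same mean on the design as on the whole cube.

**Corollary 6.** *There is an absolute constant $C$ such that, if $K$ is certified for $N$ with size $R$, then*
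$$\big|\mathbb EN(\xi)-\mathbb E_{y\in Q}N(y)\big|\le C\,K\,\Delta^{-1/4}\log(2Rp).$$

## 5. Applications

We give three applications. The first two use a design built from sparse parities, and the third uses a Reed–Solomon code.

### 5.1. Max-3XOR and Max-3SAT

Fix triples $e_1,\dots,e_p\subset\{1,\dots,n\}$. Map an assignment $a\in\{-1,1\}^n$ to the corner $x(a)$ with coordinates $x_j(a)=\prod_{i\in e_j}a_i$. Let $X$ be the image of this map, and let $\xi=x(a)$ for uniform $a$.

A corner $y$ specifies the Max-3XOR instance with equations $x_j(a)=y_j$. The assignment $a$ violates a fraction $d(x(a),y)$ of them, so the optimum is $1-\mathcal E(y)$. The following lemma is a standard expansion estimate (compare [3]).

**Lemma 7.** *Let $p\ge n$, and choose the triples independently and uniformly. With probability at least $2/3$, $\xi$ is $\Delta$-wise independent for $\Delta=\lfloor n^3/(10^4p^2)\rfloor$.*

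**Theorem 8.** *Fix $0<\epsilon\le1/4$. For all sufficiently large $n$, every semidefinite relaxation of Max-3XOR on $n$ variables of size*
$$R\le\exp\!\Big(\frac{\epsilon^2}{2000}\Big(\frac n{\log n}\Big)^{1/3}\Big)$$
*has an instance with optimum at most $\frac12+\epsilon$ and relaxed optimum greater than $1-\epsilon$. The same holds for Max-3SAT, with $\frac78+\frac\epsilon4$ and $1-\frac\epsilon4$.*

The ratios $1/2$ and $7/8$ cannot be lowered. The relaxation may even be tailored to the triples used in the proof, provided it is chosen before the right-hand sides $y$.

### 5.2. The correlation polytope

Let $\mathrm{COR}_n$ be the convex hull of the matrices $bb^\top$ with $b\in\{0,1\}^n$.

**Corollary 9.** *If $\mathrm{COR}_n$ is an affine image of an affine section of the $R\times R$ PSD cone, then $R\ge\exp(\Omega((n/\log n)^{1/3}))$.*

This raises the exponent $2/13$ of [7] to $1/3-o(1)$.

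### 5.3. Lipschitz networks

Anil, Lucas and Grosse [11] asked whether networks whose weight matrices have spectral norm at most one can approximate every 1-Lipschitz function. Recent work proves such universality results [12, 13]. Can a *small* network that is truly 1-Lipschitz always be replaced by a small network that is certifiably so?

The usual certificates have the form (4). To see this, write $\delta u=u(x)-u(y)$. A ReLU neuron with input $a$ and output $z=a_+$ satisfies
$$\delta z\,(\delta a-\delta z)=a_+(x)\,a_-(y)+a_-(x)\,a_+(y), \tag{5}$$
where $a_-=\max(-a,0)$. This has a PSD factorization of size 2. So does any square $(\delta u)^2$, and sizes add under sums.

For a network with $h$ neurons, the LipSDP certificate [14] writes (4) as a nonnegative combination of the terms (5), plus a PSD quadratic form in the differences of the inputs and neuron outputs. It therefore has size $O(p+h)$. The product of spectral norms also gives a certificate of size $O(p+h)$. Indeed, (4) telescopes over the layers, and
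$$(\delta a)^2-(\delta z)^2=(\delta a-\delta z)^2+2\,\delta z\,(\delta a-\delta z).$$

Let $q=2^m$ with $m\ge2$, and let $p=mq$. Identify the field with $q$ elements with $\{-1,1\}^m$. Let $X\subset Q$ consist of the tables of values of all polynomials of degree less than $q/2$ over that field.¹ Set $r=1/(8m)$ and
$$\bar f(u)\equiv\max\Big\{0,\ r-\min_{x\in X}\|u-x\|_1/p\Big\},\qquad u\in\mathbb R^p.$$
This is the hard function of [8], for data equal to $r$ on $X$ and with the constant level set to zero. It is 1-Lipschitz for the metric $\|u-u'\|_2/\sqrt p$.

**Theorem 10.** *A ReLU network with polynomially many neurons computes $\bar f$ exactly. If $|N-\bar f|\le r/8$ on $Q$, and $K$ is certified for $N$ with size $R$, then*
$$K\ge\frac{c\,p^{1/4}}{(\log p)^{5/4}\log(2Rp)}$$
*for an absolute constant $c>0$.*

Hence the answer is no. Polynomial size forces $K\ge p^{1/4-o(1)}$, and certifying a bounded $K$ takes size $\exp(p^{1/4-o(1)})$.

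¹ Holmgren and Wein [15] used Reed–Solomon codes in a similar role, as distributions that are efficiently recognizable but invisible to low-degree polynomials.

## 6. Extensions

Corollary 5 also applies to denser random instances. Fix $\theta>0$ and $0<\eta<1/2$, and let $n\le p\le n^{3/2-\eta}$. By lemma 7, with probability at least $2/3$ over the triples, $\Delta\ge\lfloor n^{2\eta}/10^4\rfloor$. In that event, every relaxation of size $\exp(n^{\eta/2})$ has $v(y)<\theta$ for all but a vanishing fraction of right-hand sides $y$.

The density $n^{3/2}$ is the natural limit. Above it by a polylogarithmic factor, spectral methods refute random instances in polynomial time [16].

## 7. Conclusions

A design can leave large uncertainty at almost every corner of the cube, while no small semidefinite program can certify that uncertainty at more than a tiny fraction of them. Bounded independence suffices for this failure. As a result, semidefinite relaxations need stretched-exponential size to beat a random assignment for Max-3XOR or Max-3SAT.

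We have not determined the optimal size. A linear program of size $2^n$ is exact, so the right exponent of $n$ lies between $1/3$ and $1$. The bounds also do not cover algorithms that build their constraints after seeing the whole instance.

## Appendix A. Proofs

**Proof of proposition 1.** A matrix in the relative interior of $S$ has a range containing the range of every member of $S$. After compressing to that range, $S$ contains a positive definite matrix. For $y\in Y$ the infimum $v(y)$ is finite, so strong duality holds and the dual is attained. Thus there is $H(y)\succeq0$ with $\ell_y(Z)-v(y)=\operatorname{tr}(ZH(y))$ on $S$. Hence
$$d(x,y)-\theta=\operatorname{tr}(Z_xH(y))+(v(y)-\theta).$$
The last term is nonnegative and uses one more diagonal entry. For $y\notin Y$, use the zero matrix. ∎

**Lemma A.1.** *Let $\psi$ be a random PSD matrix taking finitely many values, and let $V=\mathbb E\psi^2-(\mathbb E\psi)^2$. Then $0\preceq V\preceq\mathbb E\psi^2$ and $\|V\|_F^2\le\frac12\mathbb E\|\psi^2\|_F^2$.*

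*Proof.* We first show that PSD matrices $A$ and $B$ satisfy
$$\|(B-A)^2\|_F\le\|B^2-A^2\|_F, \tag{6}$$
a case of the Birman–Koplienko–Solomyak inequality [17]. Work in a basis in which $D=B-A$ is diagonal. Since $B^2-A^2=\frac12\big(D(A+B)+(A+B)D\big)$, its $i$th diagonal entry is $D_{ii}(A_{ii}+B_{ii})$. This has absolute value at least $D_{ii}^2$, which proves (6).

Now let $W=\mathbb E\psi^2$ and $A=W^{1/2}$. Since $V=\mathbb E(\psi-\mathbb E\psi)^2$, we have $0\preceq V\preceq W$. Also,
$$V\preceq V+(\mathbb E\psi-A)^2=\mathbb E(\psi-A)^2.$$
The Frobenius norm is monotone on PSD matrices. By Jensen's inequality and (6),
$$\|V\|_F^2\le\mathbb E\|(\psi-A)^2\|_F^2\le\mathbb E\|\psi^2-W\|_F^2=\mathbb E\|\psi^2\|_F^2-\|W\|_F^2 .$$
Add the inequality $\|V\|_F^2\le\|W\|_F^2$ to finish. ∎

**Proof of proposition 2.** Set $H_0=H$, and define
$$\psi_i=H_i^{1/2},\qquad H_{i+1}=T_\tau H_i-(T_\tau\psi_i)^2 .$$
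Fix $y$, and apply lemma A.1 to $\psi_i$ evaluated at a noisy copy of $y$. This gives $0\preceq H_{i+1}\preceq T_\tau H_i\preceq I$, so the recursion is well defined. It also gives
$$\|H_{i+1}(y)\|_F^2\le\tfrac12\,T_\tau\big(\|H_i\|_F^2\big)(y).$$
Averaging over $y$ yields $\|H_{i+1}\|^2\le\frac12\|H_i\|^2$, and $\|H_0\|^2\le R$. The stated identity follows by induction from $T_\tau H_i=(T_\tau\psi_i)^2+H_{i+1}$. ∎

**Lemma A.2.** *If the matrix-valued functions $s$ and $G$ have degrees at most $a$ and $j\ge1$, respectively, then $\|sG\|\le e\,(2j+1)^{a/2}\|s\|\,\|G\|$.*

*Proof.* Bonami's inequality [18, Theorem 9.21] states that a real polynomial $g$ of degree at most $a$ on $Q$ satisfies $\|g\|_{L_\nu}\le(\nu-1)^{a/2}\|g\|_{L_2}$ for $\nu\ge2$. The triangle inequality in $L_{\nu/2}$, applied to the sum of the squared entries, extends this to the Frobenius norm of a matrix polynomial.

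Now use $\|sG\|_F\le\|s\|_F\|G\|_F$ and Hölder's inequality, with exponent $2j+2$ for $s$ and $2+2/j$ for $G$. The resulting factors are $(2j+1)^{a/2}$ and $(1+2/j)^{j/2}\le e$. ∎

**Proof of theorem 3.**

*Step 1: Parameters.* Let
$$\tau=t/k,\qquad L=\log(3p),\qquad a=\lceil k/\tau\rceil,\qquad b=\lfloor\Delta/4\rfloor.$$
Then $k\le a\le2k^2/t$. By (3), $b\ge\Delta/5\ge6k^3L/t^2$, so $\tau b\ge3aL$. It follows that $a\le b$ and $a+b\le w$. Since $k\le aL$ and $1+\log p\le aL$, it also follows that
$$e^{-\tau a}\le e^{-k},\qquad e\,p\,(3p)^{a/2}e^{-\tau b}\le e^{-k}. \tag{7}$$

*Step 2: Approximating one square on $Q$.* Let $0\preceq\psi\preceq I$ and $f=T_\tau\psi$. We use two truncations, $s=f^{\le a}$ and $s'=f^{\le b}$. Since $\|\psi\|\le\sqrt R$,
$$\|s\|\le\sqrt R,\qquad \|f^{=j}\|\le e^{-\tau j}\sqrt R,\qquad \|s'-s\|\le\|f-s\|\le e^{-k}\sqrt R .$$
Write $f^2-ss'=(f-s)f+s(f-s')$. Because $0\preceq f\preceq I$, the first term has norm at most $\|f-s\|$. By lemma A.2 and (7), the second has norm at most
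$$\sum_{b<j\le p}e\,(2j+1)^{a/2}\,R\,e^{-\tau j}\le Re^{-k}.$$
Hence $\|f^2-ss'\|\le2Re^{-k}$.

*Step 3: Passing to the design.* Let $u\ge0$. Since $ss'$ has degree at most $w$,
$$(T_uf^2)^{\le w}=\big(T_u(f^2-ss')\big)^{\le w}+T_u\big(s(s'-s)\big)+T_u(s^2).$$
We evaluate the three terms at $\xi$.

By (2) and step 2, the first has expected Frobenius norm at most $2Re^{-k}$.

For the second, let $\xi'$ be obtained from $\xi$ by the random flips that define $T_u$. Then $\xi'$ is also $\Delta$-wise independent. By Jensen's inequality, Cauchy–Schwarz, and (2) applied to $\xi'$, the expected norm is at most
$$\mathbb E\big[\|s(\xi')\|_F\,\|(s'-s)(\xi')\|_F\big]\le\|s\|\,\|s'-s\|\le Re^{-k}.$$

The third term is PSD at every corner, because $s$ takes symmetric values.

*Step 4: Summing.* Apply proposition 2, and apply steps 2 and 3 to each $\psi_i$ with $u=(k-1-i)\tau$. Let $\Gamma$ be the sum of the $k$ PSD terms from step 3. By (2), the remainder $H_k^{\le w}(\xi)$ has expected norm at most $2^{-k/2}\sqrt R$. Since $ke^{-k}\le2^{-k/2}$, the total error is at most
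$$3kRe^{-k}+2^{-k/2}\sqrt R\le4R\,2^{-k/2}.\qquad∎$$

**Proof of theorem 4.** Let $M(x,y)=\operatorname{tr}(P(x)H(y))$. We may assume $M\not\equiv0$. We first rescale the factors, in the spirit of [19].

Compress both factors to the range of $\sum_yH(y)$. This can only reduce $R$. Let $\bar H$ maximize the determinant over the convex hull of the matrices $H(y)$; it is positive definite. Replace $H$ by $\bar H^{-1/2}H\bar H^{-1/2}$ and $P$ by $\bar H^{1/2}P\bar H^{1/2}$.

Now $I$ lies in the convex hull and maximizes the determinant there. Differentiating $\det((1-\lambda)I+\lambda H(y))$ at $\lambda=0$ gives $\operatorname{tr}H(y)\le R$, so $H/R\preceq I$. Moreover, $\operatorname{tr}P(x)$ is a convex combination of values of $M$. Therefore $\|P(x)\|_F\le\operatorname{tr}P(x)\le B$.

Let $\Gamma$ be given by theorem 3 for $H/R$. Then
$$\tilde{\mathbb E}M=\mathbb E\operatorname{tr}\big(P(\xi)\,(T_tH)^{\le w}(\xi)\big)\ge R\,\mathbb E\operatorname{tr}\big(P(\xi)\Gamma(\xi)\big)-4BR^2\,2^{-k/2}.$$
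The trace of a product of two PSD matrices is nonnegative, which completes the proof. ∎

**Proof of corollary 5.** The bound is trivial if $k=0$. Otherwise (3) holds with $t=\theta$. Let $Y=\{y:v(y)\ge\theta\}$, and let $\pi$ be its fraction of $Q$.

Since $1\le w\le\Delta-1$, every real function $g$ on $Q$ satisfies
$$\mathbb E(T_tg)^{\le w}(\xi)=\mathbb Eg(y),\qquad \mathbb E\big[\xi_i\,(T_tg)^{\le w}(\xi)\big]=e^{-t}\,\mathbb E[y_ig(y)]. \tag{8}$$
Use the first identity with $g=\mathbf 1_Y$ and the second with $g=y_i\mathbf 1_Y$. Because $d(x,y)=\frac12-\frac1{2p}\sum_ix_iy_i$, we obtain
$$\tilde{\mathbb E}\big[(d-\theta)\mathbf 1_Y\big]=\pi\Big(\frac{1-e^{-t}}2-\theta\Big)\le-\frac{\pi\theta}2 .$$
By proposition 1 and theorem 4 with $B=1$, the left side is at least $-4(R+1)^2\,2^{-k/2}$. ∎

**Proof of corollary 6.** Let $\alpha=\mathbb EN(\xi)$ and $\beta=\mathbb E_{y\in Q}N(y)$. Set
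$$k=\lceil4\log_2(R\Delta)\rceil,\qquad t=\big(30k^3\log(3p)/\Delta\big)^{1/2}.$$
Since $t=O(\Delta^{-1/2}\log^2(2Rp))$, it suffices to show that $(\alpha-\beta)^2\le5K^2t$. If $t>1$, this follows from the nonnegativity of (4). So suppose $t\le1$.

Let $U=N(\xi)-\alpha$, $g=N-\beta$, and $U'=(T_tg)^{\le w}(\xi)$. By (8) and (2), $\mathbb EU'=0$ and $\mathbb EU'^2\le\|g\|^2$. Therefore
$$\tilde{\mathbb E}(N(x)-N(y))^2=(\alpha-\beta)^2+\mathbb EU^2+\|g\|^2-2\,\mathbb E[UU']\ge(\alpha-\beta)^2 .$$
By (8) again, $\tilde{\mathbb E}\|x-y\|_2^2/p=4\tilde{\mathbb E}d\le2t$. Apply theorem 4 to (4) with $B=4K^2$. Since $R^2\,2^{-k/2}\le\Delta^{-2}$,
$$(\alpha-\beta)^2\le K^2(2t+16\Delta^{-2})\le5K^2t.\qquad∎$$

**Proof of lemma 7.** A product of $j$ distinct coordinates of $\xi$ has mean zero unless the corresponding triples cover every variable an even number of times. In that case the triples lie within some set of $h=\lfloor3j/2\rfloor$ variables. For $1\le j\le\Delta$, the probability that some $j$ triples do so is at most
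$$\binom pj\binom nh\Big(\frac hn\Big)^{3j}\le\Big(\frac{ep}j\Big)^j\Big(\frac{3ej}{2n}\Big)^{3j/2}\le\Big(\frac{23\,p\sqrt j}{n^{3/2}}\Big)^j\le4^{-j}.$$
These probabilities sum to at most $1/3$. ∎

**Proof of theorem 8.** Take $p=\lceil n/\epsilon^2\rceil$, and fix triples satisfying lemma 7. A relaxation of Max-3XOR yields a relaxation for $X$: choose one assignment for each point of $X$, and subtract the objective from one.

By (1), at least half the corners have $\mathcal E(y)\ge\frac12-\epsilon$.

For large $n$, we have $\Delta\ge\epsilon^4n/10^5$ and $\log(3p)\le2\log n$. So corollary 5 applies with $\theta=\epsilon$ and
$$k\ge\frac{\epsilon^2}{200}\Big(\frac n{\log n}\Big)^{1/3}.$$
Under the assumed bound on $R$, the fraction of corners with $v(y)\ge\epsilon$ tends to zero. Hence some corner has both $\mathcal E(y)\ge\frac12-\epsilon$ and $v(y)<\epsilon$. This is the required instance.

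For Max-3SAT, replace each equation by the four clauses that exclude its falsifying assignments. An assignment $a$ then violates exactly a fraction $d(x(a),y)/4$ of the clauses, and the same argument applies. ∎

**Proof of corollary 9.** Use the design in the preceding proof with $\epsilon=1/4$, so that $p=16n$. Write $a_i=1-2b_i$. For each triple $\{i,j,l\}$, introduce a further variable $z\in\{0,1\}$. The quadratic
$$3z+b_ib_j-2b_iz-2b_jz$$
is nonnegative on binary points, and it vanishes exactly when $z=b_ib_j$.

Setting all these quadratics to zero defines a face of $\mathrm{COR}_{17n}$ whose vertices correspond to assignments. On that face $b_ib_jb_l=zb_l$, so $x(a)$ is an affine function of the matrix entries. A description of $\mathrm{COR}_{17n}$ of size $R$ thus gives a relaxation for $X$ of size $R$ with $v=\mathcal E$. The preceding proof shows that $R\ge\exp(\Omega((n/\log n)^{1/3}))$. Other dimensions follow because $\mathrm{COR}_{n'}$ is a projection of $\mathrm{COR}_{n'+1}$. ∎

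**Proof of theorem 10.** Appendix B constructs the network. For the lower bound, let $\xi$ be uniform on $X$. The values of a random polynomial of degree less than $q/2$ at any $q/2$ points are independent and uniform. So we may take $\Delta=q/2=p/(2m)$.

We have $\bar f=r$ on $X$, and $\#X=2^{p/2}$. A corner with $\bar f(y)>0$ has $\mathcal E(y)<1/(16m)\le1/32$. By (1), such corners form a fraction at most $2^{p/2}e^{-2(15/32)^2p}$ of $Q$. This is less than $1/2$ for $p\ge8$.

Consequently $\mathbb E\bar f(\xi)-\mathbb E\bar f(y)\ge r/2$, and so $\mathbb EN(\xi)-\mathbb EN(y)\ge r/4$. Corollary 6 gives the stated bound, since $m\le\log_2p$. ∎

## Appendix B. A network for the function $\bar f$

The code $X$ has minimum distance $q/2+1$ in symbols. The Berlekamp–Welch algorithm corrects up to $q/4$ symbol errors in polynomial time. Hence a polynomial-size Boolean circuit computes a map $D:Q\to X$ that corrects that many errors. When decoding fails, let it return a fixed codeword.

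Implement the gates of the circuit by $\min$, $\max$ and negation. This extends $D$ to a map on $[-1,1]^p$ that is 1-Lipschitz in the supremum norm.

Split $[-\frac12,\frac12]$ into $p+1$ equal intervals. Let $\phi_j$ be the continuous function that is $-1$ to the left of the $j$th interval, $+1$ to its right, and affine on it. For $u\in\mathbb R^p$, apply $\phi_j$ to each coordinate and define
$$b^j=\phi_j(u),\qquad g_j(u)=r-\frac{\|u-D(b^j)\|_1}p-\max_i\big(1-|b^j_i|\big).$$

Round $b^j$ to a nearest corner, and let $x'\in X$ be the result of decoding that corner. Then $\|D(b^j)-x'\|_\infty\le\max_i(1-|b_i^j|)$. Therefore
$$g_j(u)\le r-\|u-x'\|_1/p\le\bar f(u).$$

Conversely, suppose $\bar f(u)>0$, and let $x\in X$ be nearest to $u$ in $\ell_1$. Then $\|u-x\|_1<q/8$. Some interval, say the $j$th, has no coordinate of $u$ in its interior, so $b^j$ is a corner. If $b^j_i\ne x_i$, then $|u_i-x_i|\ge\frac12$. There are thus fewer than $q/4$ errors, so $D(b^j)=x$ and $g_j(u)=\bar f(u)$.

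Hence $\bar f=\max(0,g_1,\dots,g_{p+1})$. This expression uses polynomially many affine maps, minima and maxima, so it is a ReLU network of polynomial size.

## References

1. J. Håstad, Some optimal inapproximability results, *J. ACM* 48 (2001).
2. D. Grigoriev, Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity, *Theoret. Comput. Sci.* 259 (2001).
3. G. Schoenebeck, Linear level Lasserre lower bounds for certain k-CSPs, *FOCS* 2008.
4. S. O. Chan, J. R. Lee, P. Raghavendra and D. Steurer, Approximate constraint satisfaction requires large LP relaxations, *FOCS* 2013.
5. P. Kothari, R. Meka and P. Raghavendra, Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs, *STOC* 2017.
6. J. Brown-Cohen and P. Raghavendra, Extended formulation lower bounds for refuting random CSPs, *SODA* 2020.
7. J. R. Lee, P. Raghavendra and D. Steurer, Lower bounds on the size of semidefinite programming relaxations, *STOC* 2015.
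8. J. C. Regier and P. B. Stark, Mini-minimax uncertainty quantification for emulators, arXiv:1303.3079.
9. B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra and A. Potechin, A nearly tight sum-of-squares lower bound for the planted clique problem, *FOCS* 2016.
10. J. Gouveia, P. Parrilo and R. Thomas, Lifts of convex sets and cone factorizations, *Math. Oper. Res.* 38 (2013).
11. C. Anil, J. Lucas and R. Grosse, Sorting out Lipschitz function approximation, *ICML* 2019.
12. A. Goujon, Universality of certifiably 1-Lipschitz ReLU networks, arXiv:2611.37762.
13. D. Murari, T. Furuya and C.-B. Schönlieb, Universal approximation by 1-Lipschitz networks: the vector-valued case, arXiv:2612.03560.
14. M. Fazlyab, A. Robey, H. Hassani, M. Morari and G. Pappas, Efficient and accurate estimation of Lipschitz constants for deep neural networks, *NeurIPS* 2019.
15. J. Holmgren and A. Wein, Counterexamples to the low-degree conjecture, *ITCS* 2021.
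16. S. Allen, R. O'Donnell and D. Witmer, How to refute a random CSP, *FOCS* 2015.
17. M. Birman, L. Koplienko and M. Solomyak, Estimates of the spectrum of a difference of fractional powers of selfadjoint operators, *Izv. Vyssh. Uchebn. Zaved. Mat.* (1975).
18. R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
19. J. Briët, D. Dadush and S. Pokutta, On the existence of 0/1 polytopes with high semidefinite extension complexity, *Math. Program.* 153 (2015).
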